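\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\TT}{\mathbb T}
\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mU}{\mathcal U}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\g}{\mathfrak g}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
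\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title{A scattering diagram for the Donaldson--Thomas theory of projective three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I prove that the descendent Donaldson--Thomas theory of $\PP^3$ in every rank is generated by line bundles. The virtual classes of moduli spaces of Gieseker stable sheaves of positive dimension, of stable pairs, and of Bridgeland stable complexes are finite sums of iterated brackets of line bundles in Joyce's Lie algebra. They are computed by a plane scattering diagram with three initial rays at each integer, a three-dimensional counterpart of Bousseau's diagram for $\PP^2$. The same holds on the quadric threefold once the spinor bundles are added. On every Fano threefold of Picard rank one, a $K$-theoretic diagram exists and is determined by a strip along its boundary. The Virasoro constraints for $\PP^3$ and the quadric follow without the use of Gromov--Witten theory.
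\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Moduli spaces of stable sheaves on a Fano threefold carry virtual classes by the work of Thomas \cite{Tho}. Their virtual dimension is usually positive, and the numbers to be computed are integrals of descendent classes. The basic example is $\PP^3$. It is there that Oblomkov, Okounkov and Pandharipande discovered Virasoro constraints for stable pairs \cite{Pan}, whose stationary part was later deduced from Gromov--Witten theory in \cite{MOOP}. In rank one, the integrals are accessible by torus localization. In higher rank, the fixed loci are nontrivial moduli spaces themselves.

Joyce's wall-crossing theory \cite{GJT,Joy} places virtual classes in a Lie algebra constructed from the Euler form. For an acyclic quiver with relations, it expresses every virtual class through brackets of the simple representations. Bojko \cite{Boj} transferred this description to sheaves on $\PP^2$ and $\PP^1\times\PP^1$ by derived equivalences. Since brackets preserve the Virasoro constraints by Bojko--Lim--Moreira \cite{BLM}, he obtained the constraints for these surfaces. Earlier, Bousseau \cite{Bou} had computed the Betti numbers of moduli of sheaves on $\PP^2$ from a scattering diagram whose initial rays are line bundles.

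The argument through quivers stops in dimension two. The Beilinson algebra of $\PP^3$ has global dimension three, so its relations do not give the obstruction theory of sheaves. Moreover, any path to a trivial stability condition of the quiver meets semistable objects with $\Ext^3\neq0$, where the wall-crossing formula does not apply.

In this paper I stay among the geometric stability conditions, where $\Ext^3$ vanishes on all the objects that occur. I show that this region is already large enough to break every virtual class into line bundles in finitely many steps.

\subsection{Results about classical moduli spaces}
Let $X$ be $\PP^3$ or the smooth quadric threefold $Q$, and let $S$ be the spinor bundle on $Q$ with $c_1(S)=-H$. Joyce's Lie algebra $\g_X=\bigoplus_v\g_v$ is graded by $K$-theory classes. An element of $\g_v$ is a linear function on the weight zero descendents of degree $1-\chi(v,v)$, and the bracket is the residue \eqref{eq:bracket}. A proper moduli space $M$ of stable objects with a virtual class defines an element $[M]^\vir\in\g_v$, which is the collection of its descendent integrals. An exceptional object of class $v$ defines the class of a point, written $e^v$.

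\begin{theorem}\label{thm:first}
Let $X=\PP^3$ or $Q$. Let $M$ be one of the following spaces, and assume that it contains no strictly semistable objects:
\begin{enumerate}
\item[(I)] a moduli space of Gieseker semistable sheaves of positive dimension and any rank;
\item[(II)] a moduli space of Pandharipande--Thomas stable pairs;
\item[(III)] a moduli space of semistable objects of non-integral phase for one of the Bayer--Macr\`i--Toda stability conditions of Theorem \ref{thm:BMS}.
\end{enumerate}
Then $[M]^\vir$ is a finite rational combination of iterated brackets of the elements $e^{\pm[\mO(k)]}$, together with $e^{\pm[S(k)]}$ if $X=Q$. The combination is produced by the numerical recursion of \S\ref{sec:recursion}.
\end{theorem}

Part (I) includes the Hilbert schemes of points and curves. Each descendent integral on any of these spaces thus becomes a finite sum of iterated residues.

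\begin{corollary}\label{cor:vir}
The spaces in Theorem \ref{thm:first} satisfy the Virasoro constraints of \cite{BLM}. In particular, the Virasoro conjecture for stable pairs on $\PP^3$ holds with arbitrary descendents.
\end{corollary}

\subsection{What is the scattering diagram?}\label{sec:what}
For a real polynomial $P(t)=\sum_{j\le3}p_jt^j$, set
\begin{equation}\label{eq:theta}
\theta_P(v)=\frac1{H^3}\sum_j j!\,p_j\,H^{3-j}\ch_j(v),\qquad\text{so that}\qquad\theta_P(\mO(k))=P(k).
\end{equation}
Let $\mathsf U$ be the space of monic cubics with real roots $t_1<t_2<t_3$. Each $P\in\mathsf U$ determines an abelian category $\mC_P$ of Bridgeland semistable objects on which $\theta_P$ vanishes. The space $\mathsf U$ is the disjoint union of the half-planes
\begin{equation}\label{eq:slice}
\mathsf H_\kappa:\quad(t_1,t_2,t_3)=\big(x-\kappa s,\ x,\ x+(1-\kappa)s\big),\qquad x\in\RR,\ s>0,
\end{equation}
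for $0<\kappa<1$. I think of $s=t_3-t_1$ as time. In each half-plane, a class $v$ travels along the curve $\theta_P(v)=0$ and carries an element $z_P(v)\in\g_v$. When several curves meet, the ordered product of the exponentials of these elements is the same before and after the collision. Definition \ref{def:diagram} makes this precise.

\begin{theorem}\label{thm:diagram}
Let $X=\PP^3$ or $Q$. There is a unique scattering diagram $z$ with values in $\g_X$ whose only nonzero elements for $s\le\frac12$ are the $z_P(v)=e^v$ with
\begin{enumerate}
\item $v$ the class of $\mO(k)[3-j]$, when $t_j=k\in\ZZ$;
\item $v$ the class of $S(k)[1]$, when $X=Q$, all $t_j$ lie in $(k-1,k)$, and $\theta_P(S(k))=0$.
\end{enumerate}
Each $z_P(v)$ is obtained from these elements by finitely many collisions. If all objects of class $v$ in $\mC_P$ are stable, then $z_P(v)$ is the virtual class of their moduli space. In general, it computes their $K$-theoretic invariant $\varepsilon_P(v)$ on tautological classes by the Riemann--Roch formula \eqref{eq:lift}.
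\end{theorem}

\subsection{Other Fano threefolds and earlier work}
The invariants $\varepsilon_P(v)$ are those of Karpov--Moreira \cite{KM}. They lie in an associative algebra $\KK$ and are defined in greater generality.

\begin{theorem}\label{thm:fano}
Let $X$ be a smooth Fano threefold of Picard rank one and index $\iota$. The invariants $\varepsilon_P(v)$ form a scattering diagram with values in $\KK$. Each of them is a finite Lie polynomial, depending only on numerical data, in the invariants of categories $\mC_{P'}$ with $s\le\frac12$. Each such category is contained in a twist of $\langle\mO(1),\dots,\mO(\iota-1)\rangle^\perp$.
\end{theorem}

For a cubic threefold, the last category is generated by the Kuznetsov component and $\mO$. For $\iota=1$, the last statement is empty.

The plan of the proof follows Bousseau \cite{Bou}: show that the invariants form a consistent diagram, find its initial rays, and prove that they determine it. Definition \ref{def:diagram} is a form of the wall-crossing structures of Kontsevich--Soibelman \cite{KS}. Monotone quantities along rays were used for $\PP^2$ in \cite{Bou,BDLP}. The description of stability conditions by interlacing roots and Proposition \ref{prop:li} are due to Li \cite{Li2}, who also suggested that his construction might lead to a version of Bousseau's diagram for threefolds. Gieseker and stable pair chambers were located among Bridgeland stability conditions by Jardim--Lo--Maciocia--Martinez \cite{JLMM}. The local wall-crossing formula comes from \cite{KM}. Karpov \cite{Kar} used it to express the invariants of positive rank through those of rank zero on a class of Fano threefolds that includes $\PP^3$. The new steps here are the construction of the diagram, the computation of its initial rays in \S\ref{sec:initial}, and the termination of the recursion in \S\ref{sec:recursion}.

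\subsection{Future directions}
I do not compute the initial rays when $\iota\le2$. It is natural to expect an explicit answer for $V_5$ and $V_{22}$, which have full exceptional collections. For the remaining threefolds, one would like to remove $\mO$ from the last statement of Theorem \ref{thm:fano} and keep only line bundles and moduli of objects in the Kuznetsov component as initial data.

\section*{Notation and conventions}
I work over $\mathbb C$. Throughout, $X$ is a smooth Fano threefold with $\operatorname{Pic}X=\ZZ H$ and $K_X=-\iota H$.
\begin{center}
\begin{tabular}{p{2.6cm}p{10.4cm}}
$\Lambda$ & The numerical Grothendieck group of $X$, a lattice of rank four.\\
$\mM_X$, $\mE$ & The derived stack of perfect complexes and its universal object.\\
$\mP_\sigma(\phi)$ & The category of $\sigma$-semistable objects of phase $\phi$.\\
$\phi^+,\phi^-$ & The largest and smallest Harder--Narasimhan (HN) phases.\\
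$m_j$, $m$ & For $P\in\mathsf U$, the forms $m_j=\theta_{P/(t-t_j)}$ and $m=m_1+m_2+m_3$.\\
$\Lambda_P$ & The set of $v\in\Lambda\setminus\{0\}$ with $\theta_P(v)=0$ and all $m_j(v)\ge0$.\\
$w\le v$ & Both $w\in\Lambda_P$ and $v-w\in\Lambda_P\cup\{0\}$.
\end{tabular}
\end{center}
The forms $\theta_P,m_1,m_2,m_3$ are coordinates on $\Lambda_\RR$ and depend continuously on $P$. Hence $m>0$ on $\Lambda_P$. As $P$ ranges over a compact set, only finitely many classes lie in some $\Lambda_P$ with $m$ below a given bound.

\section{Semistable objects and cubic polynomials}

\subsection{Background on stability conditions}
For $\beta\in\RR$, let $\Coh^\beta$ be the tilt of $\Coh(X)$ at the Mumford slope $\beta$. For $R=(t-\beta)^2-\alpha^2$ with $\alpha>0$, the \emph{tilt slope} on $\Coh^\beta$ is $\theta_R/\theta_{t-\beta}$, or $+\infty$ if the denominator vanishes. The second tilt $\mA_R$ consists of the objects $E$ with a triangle $F[1]\to E\to T$, where all HN tilt slopes of $F$ are $\le0$ and all those of $T$ are $>0$. I say that $R$ \emph{interlaces} $P\in\mathsf U$ if $t_1<\beta-\alpha<t_2<\beta+\alpha<t_3$. Equivalently, $R$ is a convex combination of the three quadratics $P/(t-t_j)$ with positive coefficients.

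\begin{theorem}[\cite{BMT,BMS,Mac,Sch,Li1}]\label{thm:BMS}
If $R$ interlaces $P$, then $\sigma_{P,R}=(\mA_R,-\theta_P+i\theta_R)$ is a Bridgeland stability condition with the support property on $\Lambda$. It depends continuously on $(P,R)$.
\end{theorem}

To compare with \cite[\S8]{BMS}, write $P=(t-\beta)^3-3b(t-\beta)^2-6a(t-\beta)+cR$. Interlacing is then their inequality $6a>\alpha^2+3|b|\alpha$. Changing $c$ is a \emph{shear} of the central charge, which preserves the heart and its semistable objects. Any phase in $(0,1)$ can be moved to $\frac12$ by a shear. Also, $E(-k)$ has the same HN phases for $\sigma_{P,R}$ as $E$ has for $\sigma_{P(t-k),R(t-k)}$.

I use three standard facts about tilt stability \cite{BMT,BMS,MS}.
\begin{enumerate}
\item[(T1)] The shift of $\mO(k)$ that lies in $\Coh^\beta$ is tilt-stable.
\item[(T2)] The category $\mP(0)$ consists of the objects $E$ with a triangle $F\to E\to T[-1]$, where $F$ is zero or tilt-semistable of slope $0$ and $T$ is a sheaf of finite length.
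\item[(T3)] Call a pure sheaf of dimension at least two \emph{weakly semistable} if it is semistable for the reduced Hilbert polynomial modulo constants. Fix $v$ with $\ch_0>0$, or with $\ch_0=0<H^2\ch_1$. Suppose that $\theta_R(v)=0<\theta_{t-\beta}(v)$ and $\alpha\gg0$. Then the tilt-semistable objects with the same $\ch_{\le2}$ as $v$ are exactly the weakly semistable sheaves with this $\ch_{\le2}$.
\end{enumerate}
The point in (T3) lies above the largest of the nested semicircular walls for $v$. By (T2), an exact sequence $0\to E'\to E\to E''\to0$ in $\mP(0)$ gives an exact sequence
\begin{equation}\label{eq:les}
0\to F'\to F\to F''\to T'\to T\to T''\to0
\end{equation}
in $\Coh^\beta$. Here $F/F'\subset F''$ is zero or tilt-semistable of slope $0$. If $F'=F$, then $F''\subset T'$, which forces $F''=0$.

I also need the following form of the local finiteness of walls \cite[\S9]{Bri}.

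\begin{lemma}\label{lem:local}
Let $\sigma=\sigma_{P,R}$, and suppose that the central charge of $v$ lies in $\RR_{>0}e^{i\pi\phi}$. The following hold for $\sigma'$ sufficiently close to $\sigma$.
\begin{enumerate}
\item Every $\sigma'$-semistable object of class $v$ and phase near $\phi$ lies in $\mP_\sigma(\phi)$.
\item The $\sigma'$-HN factors of every $E\in\mP_\sigma(\phi)$ of class $v$ lie in $\mP_\sigma(\phi)$. Hence $\sigma'$-semistability of $E$ can be tested on its subobjects in $\mP_\sigma(\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The HN factors of the objects in question, for either stability condition, have phases near $\phi$. They therefore have bounded mass. By the support property, the classes of all steps of the filtrations lie in a fixed finite set. Take $\sigma'$ so close to $\sigma$ that strict inequalities between the phases of these classes persist. In (1), a $\sigma$-destabilizing subobject would then destabilize for $\sigma'$. In (2), the class of a step of the $\sigma'$-HN filtration has $\sigma$-phase at most $\phi$ by semistability, and at least $\phi$ by the choice of $\sigma'$. So every step lies in $\mP_\sigma(\phi)$.
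\end{proof}

\subsection{The categories $\mC_P$}
Define $\mC_P=\mP_{\sigma_{P,R}}(\frac12)$. An object of $\mA_R$ has phase greater than $\frac12$ exactly when $\theta_P$ is positive on it. I include the short proof of the next result of Li.

\begin{proposition}[\cite{Li2}]\label{prop:li}
The category $\mC_P$ does not depend on $R$, and the classes of its nonzero objects lie in $\Lambda_P$. For $E,F\in\mC_P$, one has $\Ext^i(E,F)=0$ unless $0\le i\le2$.
\end{proposition}

\begin{proof}
Consider a path $\sigma_u=\sigma_{P_u,R_u}$ and an object $E$ with $\phi^+_{u_0}(E)=\frac12$. Apply Lemma \ref{lem:local} to its first HN factor. For $u$ near $u_0$, the number $\phi_u^+(E)-\frac12$ then has the sign of $\theta_{P_u}(w)$, where $w$ is one of finitely many classes of nonzero objects of $\mP_{\sigma_{u_0}}(\frac12)$. The same holds for $\phi^-$.

If $P_u$ is constant, the conditions $\phi^\pm_u(E)=\frac12$ are therefore open and closed. This proves independence of $R$. It follows that $\theta_R(E)>0$ for every nonzero $E\in\mC_P$ and every interlacing $R$. Passing to limits gives $m_j(E)\ge0$.

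Now take $P_u=P(t-u)$ and $R_u=R(t-u)$. Then $\frac d{du}\theta_{P_u}(w)=-m(w)<0$ at $u_0$ for the classes $w$ above. So $\phi_u^+(E)-\frac12$ changes sign from positive to negative at each of its zeros, and it has at most one zero. For nonzero $E\in\mC_P$, this gives $\phi^+(E(-\iota))<\frac12$. By Serre duality, $\Ext^i(E,F)^*=\Hom(F,E(-\iota)[3-i])$, which vanishes for $i\ge3$.
\end{proof}

\begin{lemma}\label{lem:lines}
Every line bundle is stable for every $\sigma_{P,R}$. Moreover,
\[
\phi(\mO(k))>\tfrac12\ \text{ if }k>t_3,\qquad\phi(\mO(k)[2])<\tfrac12\ \text{ if }k<t_1,\qquad\mO(k)[3-j]\in\mC_P\ \text{ if }k=t_j.
\]
\end{lemma}

\begin{proof}
Suppose first that $R(k)=0$, and argue as in \cite{MP}. The object $F=\mO(k)$ or $\mO(k)[1]$ of $\Coh^\beta$ lies in $\mP(0)$. By (T1) and \eqref{eq:les}, a proper subobject of $F$ in $\mP(0)$ has the form $T'[-1]$. It is zero because $\Ext^i(T',\mO(k))=0$ for $i\le2$. So $F$ is stable.

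The set of $(P,R)$ where $\mO(k)$ is stable is thus open and nonempty. At a point of its closure, $\mO(k)$ is semistable. If $R(k)\neq0$ there, then after a shear, a shift of $\mO(k)$ lies in $\mC_P$. So $P(k)=0$, and two of the $m_j$ vanish on $\mO(k)$. By Proposition \ref{prop:li}, they vanish on all its Jordan--H\"older factors. The classes of the factors are therefore positive multiples of one primitive class, and $\mO(k)$ is stable. The space of pairs $(P,R)$ is connected, which proves the first claim.

By (T1), the heart $\mA_R$ contains $\mO(k)$ if $k>\beta+\alpha$, it contains $\mO(k)[1]$ if $|k-\beta|<\alpha$, and it contains $\mO(k)[2]$ if $k<\beta-\alpha$. The remaining claims follow from the sign of $P(k)$.
\end{proof}

\subsection{The initial rays}\label{sec:initial}
The next lemma combines stability of line bundles with Serre duality, in the spirit of \cite{Li1}.

\begin{lemma}\label{lem:orth}
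Let $k$ be an integer with $t_3<k<t_1+\iota$. If all HN phases of $E$ lie in $[\frac12,\frac32]$, then $\RHom(\mO(k),E)$ is concentrated in degree zero. If $E\in\mC_P$, then it vanishes.
\end{lemma}

\begin{proof}
For $i<0$, one has $\phi^+(E[i])\le\frac12<\phi(\mO(k))$, so $\Ext^i(\mO(k),E)=0$. For $i>0$, this group is dual to $\Hom(E,\mO(k-\iota)[3-i])$. The target has phase less than $\frac12$ by Lemma \ref{lem:lines}, so the group again vanishes. If $E\in\mC_P$, apply the result to both $E$ and $E[1]$.
\end{proof}

\begin{proposition}\label{prop:initial}
Suppose that $t_3-t_1\le\frac12$, and put $k=\lceil t_1\rceil$. Then
\[
\mC_P\subset\langle\mO(k+1),\dots,\mO(k+\iota-1)\rangle^\perp.
\]
If $X=\PP^3$ or $Q$, then $\mC_P=0$ except in the two cases listed in Theorem \ref{thm:diagram}. In those cases, it consists of the direct sums of copies of $\mO(k)[3-j]$ or of $S(k)[1]$, respectively.
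\end{proposition}

\begin{proof}
After a twist, $k=0$. All roots then lie in $(-1,1)$, and the first claim follows from Lemma \ref{lem:orth}. On $\PP^3$, the orthogonal of $\mO(1),\mO(2),\mO(3)$ consists of the sums of shifts of $\mO$. Lemma \ref{lem:lines} finishes this case.

On $Q$, there is a full exceptional collection $(S,\mO,\mO(1),\mO(2))$ with $\RHom(S,\mO)=\mathbb C^4$, and an exact sequence $0\to S\to\mO^4\to S(1)\to0$ \cite{Kap}. Hence $\ch(S)=2-H+H^3/12$, and
\[
\theta_P(S)=\tfrac12-(t_1t_2+t_1t_3+t_2t_3)-2t_1t_2t_3,\qquad\theta_P(\mO)=-t_1t_2t_3.
\]

Suppose that $t_1\le0\le t_3$. Then $t_1t_3+t_2(t_1+t_3)\le\frac14$ and $|t_1t_2t_3|\le\frac1{32}$. Therefore $\theta_P(S)\ge\frac3{16}>4|\theta_P(\mO)|$. A stable object of $\mC_P$ is an indecomposable object of $\langle S,\mO\rangle$, the derived category of the Kronecker quiver with four arrows. Up to shift, it is either $\mO$ or the cone of a map $S^b\to\mO^a$ with $b>0$ and $a\le4b$. The form $\theta_P$ does not vanish on such a cone. So only shifts of $\mO$ occur.

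Otherwise, all roots lie in $(-1,0)$. Lemma \ref{lem:orth} applies to $\mO,\mO(1),\mO(2)$ and gives $\mC_P\subset\langle S\rangle$. Thus $\mC_P=0$ unless $\theta_P(S)=0$, which I now assume. The same lemma shows that $\RHom$ from each of the three line bundles is $t$-exact for the heart $\mathcal H=\mP[\frac12,\frac32)$. The cohomology objects of $S$ for this heart therefore lie in $\langle S\rangle$. One of them is nonzero, so some shift $S[n]$ lies in $\mathcal H$. The objects of $\mathcal H$ with $\theta_P=0$ are those of $\mC_P$, so $S[n]\in\mC_P$. Finally, $n\in\{0,1,2\}$ by the construction of $\mA_R$, and $n$ is odd because $m_1(S)=t_2(1+t_3)+t_3(1+t_2)<0$.
\end{proof}

\subsection{Sheaves and stable pairs}
The classical moduli problems are all found among the categories $\mC_P$. For positive rank, compare \cite{JLMM}.

\begin{proposition}\label{prop:classical}
Let $v$ be the class of a sheaf of positive dimension. There is a $P\in\mathsf U$ such that the objects of class $v$ in $\mC_P$ are exactly the Gieseker semistable sheaves of class $v$.

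Let $v$ be the class of a stable pair complex $I^\bullet=[\mO\to G]$. There is a $P\in\mathsf U$ such that the objects of class $-v$ in $\mC_P$ are exactly the shifts $I^\bullet[1]$ of the stable pair complexes of class $v$.
\end{proposition}

\begin{proof}
Suppose first that $v$ is as in (T3). Choose $R$ as there, and choose $P$ with $\theta_P(v)<0$ by taking the parameter $a$ large. An object $E\in\mP(0)$ of class $v$ is an extension of some $T[-1]$ by a weakly semistable sheaf $F$. For a subobject $E'$ as in \eqref{eq:les}, apply (T3) to $F'\oplus F/F'$. It shows that $F'$ is a saturated subsheaf with $\ch_{\le2}(F')=\lambda\ch_{\le2}(v)$ for some $\lambda\in[0,1]$. By (T3) again, every such subsheaf is a subobject of $E$ in $\mP(0)$. One has
\[
[E']=\lambda v+n[\mO_x],\qquad n=\chi(E')-\lambda\chi(v).
\]
Change $\beta$ slightly, so that $\theta_R(v)$ becomes nonzero with a prescribed sign. By Lemma \ref{lem:local}, the semistable objects of class $v$ and phase near $0$ are the objects $E$ above that no $E'$ destabilizes. The central charge of $\mO_x$ is real and negative. So $E'$ destabilizes exactly when $n\,\theta_R(v)>0$.

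Let $\theta_R(v)>0$. Taking $E'=F$ shows that a semistable $E$ has $T=0$. For a sheaf $E$, one has $\chi(E')\le\chi(F')$, with equality for $E'=F'$. Semistability thus means that $\chi(F')\le\lambda\chi(E)$ for all the subsheaves $F'$. This is Gieseker semistability.

Let $\theta_R(v)<0$, with $v$ of rank one and $c_1=0$. Then $F$ is an ideal sheaf, and $F'$ is $0$ or $F$. If $F'=F$, the quotient $E''$ is $T''[-1]$, so $n\ge0$. If $F'=0$, then $E'=T'[-1]$ destabilizes unless it is zero. So $E$ is semistable exactly when $\Hom(\mO_x[-1],E)=0$ for all $x$. These conditions characterize stable pair complexes \cite[\S6]{Bay}. In both cases, a shear moves the phase of $E$ or of $E[1]$ to $\frac12$.

It remains to treat sheaves of dimension one. Choose $\beta\in\QQ$ with $\theta_{(t-\beta)^3}(v)=0$. Put $R=(t-\beta)^2-1$ and $P_c=(t-\beta)^3-c^2(t-\beta)$ for $c\ge2$. With $\ell=\theta_{t-\beta}$ and $q=\theta_{(t-\beta)^2}$, one has
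\[
(m_1,m_2,m_3)=(q-c\ell,\ q-c^2\rk,\ q+c\ell).
\]
On a class $w\le v$, these three numbers lie in $[0,q(v)]$. Since $\ell$ and $\rk$ take discrete values, both vanish on $w$ when $c\gg0$. Then $\theta_{P_c}(w)$ is independent of $c$. By Lemma \ref{lem:local}, the set of objects of class $v$ in $\mC_{P_c}$ is constant for $c\gg0$.

Let $E$ be in this set, with triangle $F[1]\to E\to T$ as in the definition of $\mA_R$. If $F\neq0$, then $\ell(F)>0$, so $F[1]$ destabilizes $E$ for large $c$. Hence $E\in\Coh^\beta$. An object of $\Coh^\beta$ with $\ell=0$ has rank $\le0$, with equality only for sheaves of dimension at most one. So $E$ is such a sheaf, and testing its subsheaves shows that it is Gieseker semistable.

Conversely, let $E$ be a Gieseker semistable sheaf of class $v$, and let $E'\subset E$ in $\mA_R$. Then $E'\in\Coh^\beta$. If $\ell(E')=0$, the quotient also lies in $\Coh^\beta$ and has $\ell=0$. Both have rank zero, so $E'$ is a subsheaf and does not destabilize. Otherwise, $\ell(E')$ is bounded below by a positive constant, while $\theta_{P_2}(E')$ is bounded above by the mass of $E$ for $\sigma_{P_2,R}$. Hence $\theta_{P_c}(E')<0$ for all such $E'$ once $c$ is large.
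\end{proof}

\section{Lie algebras of invariants}

\subsection{The $K$-Hall algebra}\label{sec:KHall}
Let $\Mf_P(v)\subset\mM_X$ be the stack of objects of class $v$ in $\mC_P$. It is open and of finite type by \cite{PiT}, and it has a proper good moduli space by \cite[\S7]{AHLH}. To apply these results, take $R$ with rational coefficients, so that $\mA_R$ is Noetherian. The walls for a given class are then rational hyperplanes in the coefficients of $P$, and $P$ may be replaced by a rational point of the same stratum. For the same reason, HN filtrations define $\Theta$-stratifications \cite[\S7]{AHLH}. By Proposition \ref{prop:li}, the stack $\Mf_P(v)$ is quasi-smooth.

I recall the construction of Karpov--Moreira \cite{KM}. For $v\neq0$, let $\KK_v$ be the rational $K$-homology of the rigidified stack of complexes of class $v$. Its elements are functionals on perfect complexes of weight zero, defined compatibly over auxiliary bases. A quasi-smooth open substack $\Mf$ with a proper good moduli space defines the element $\delta\colon V\mapsto\chi(\Mf,V)$. On $\mM_X\times\mM_X$, put
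\[
N_+=\RHom(\mE_2,\mE_1)[1],\qquad N_-=\RHom(\mE_1,\mE_2)[1].
\]
The product on $\KK=\bigoplus\KK_v$ is
\begin{equation}\label{eq:product}
(\varphi*\psi)(V)=(-1)^{\rk N_-}(\varphi\boxtimes\psi)\Big(\big[V(\mE_1\oplus\mE_2)\otimes\Sym N_+^\vee\otimes\Sym N_-\otimes\det N_-\big]_0\Big),
\end{equation}
where $[\,\cdot\,]_0$ is the part of weight zero for both factors. In \cite{KM}, this product is introduced on the stack of objects of a Noetherian heart. The formula does not mention the heart, so it is compatible with the pushforward to $\mM_X$. Each product below is taken within one cone $\Lambda_P$, between elements that come from a single heart $\mA_R$.

\begin{theorem}[\cite{KM}, based on \cite{HL}]\label{thm:KM}
The product $*$ is associative. Let $\sigma,\sigma'$ be stability conditions on a Noetherian heart $\mA_R$. Suppose that the stack of $\sigma$-semistable objects of class $w$ is $\Theta$-stratified by finitely many entire $\sigma'$-HN strata. Suppose that this stack and the stacks of the HN factors are quasi-smooth and of finite type, with proper good moduli spaces. Then
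\[
\delta^\sigma(w)=\sum\delta^{\sigma'}(w_1)*\dots*\delta^{\sigma'}(w_n),
\]
where the sum runs over the HN types, written in order of decreasing phase.
\end{theorem}

Let $\delta_P(v)$ be the element defined by $\Mf_P(v)$. The invariants $\varepsilon_P(v)$ are given by
\begin{equation}\label{eq:log}
\sum_{v\in\Lambda_P}\varepsilon_P(v)=\log\Big(1+\sum_{v\in\Lambda_P}\delta_P(v)\Big),
\end{equation}
and they are zero for $v\notin\Lambda_P$. If all objects of class $v$ are stable, then $\varepsilon_P(v)=\delta_P(v)$.

\begin{example}\label{ex:exceptional}
Let $\mC_P$ consist of the sums of copies of one exceptional object of class $v$. Then $\Mf_P(nv)=BGL_n$. By \eqref{eq:product}, the number $\delta_P(v)^{*n}(V)$ is the constant term of $V(y_1,\dots,y_n)\prod_{i\neq j}(1-y_i/y_j)$. The Weyl integration formula gives $\delta_P(v)^{*n}=n!\,\delta_P(nv)$. Hence $\varepsilon_P(nv)=0$ for $n\ge2$.
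\end{example}

\subsection{Joyce's Lie algebra}\label{sec:joyce}
For the rest of this section, $X=\PP^3$ or $Q$. Let $u$ run over a full exceptional collection, and put $\mU_u=\RHom(u,\mE)$. In $K$-theory,
\begin{equation}\label{eq:kunneth}
\RHom(\mE_1,\mE_2)=\sum_{u,u'}c_{uu'}\,\mU_u^\vee\boxtimes\mU_{u'}
\end{equation}
for integers $c_{uu'}$ determined by the Euler form.

The descendent algebra $\TT_v$ is freely generated over $\QQ$ by symbols $\tau_i(u)$ of degree $i>0$, which stand for $\ch_i(\mU_u)$. Set $\tau_0(u)=\chi(u,v)$. The \emph{weight zero descendents} $\TT_v^0$ form the kernel of the derivation $\mathsf R_{-1}\colon\tau_i(u)\mapsto\tau_{i-1}(u)$. They can be integrated without choosing a universal object. For $v\neq0$, let $\g_v$ be the dual of the part of $\TT^0_v$ of degree $1-\chi(v,v)$.

Given $a\in\g_v$ and $b\in\g_w$ with $v+w\neq0$, extend them to homogeneous functionals on $\TT_v$ and $\TT_w$. Put $N(z)=e^zN_++e^{-z}N_-$. Its Euler class is defined by multiplicativity and the rule $\mathsf e(e^zN)=\sum_ic_i(N)z^{\rk N-i}$. Joyce's bracket \cite{GJT,Joy} is
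\begin{equation}\label{eq:bracket}
\int_{[a,b]}D=\Res_{z=0}\int_{a\times b}\frac{D(e^z\mE_1\oplus\mE_2)}{\mathsf e(N(z))}\,dz.
\end{equation}
It is independent of the extensions. By \eqref{eq:kunneth}, it depends only on the Euler form. The shift $\mE\mapsto\mE[1]$ preserves the bracket and sends $e^v$ to $e^{-v}$.

\subsection{From $K$-theory to descendents}
A \emph{tautological class} is a polynomial in the exterior powers and determinants of the $\mU_u$ and $\mU_u^\vee$. Its Chern character is a series of descendents. So is the Todd class of $T^\vir=\mO-\RHom(\mE,\mE)$. I say that $a\in\g_v$ \emph{lifts} $\varphi\in\KK_v$ if
\begin{equation}\label{eq:lift}
\varphi(V)=\int_a\ch(V)\td(T^\vir)\qquad\text{for all tautological }V\text{ of weight zero.}
\end{equation}
Suppose that all objects of $\Mf_P(v)$ are stable. Its rigidification is then a proper quasi-smooth algebraic space $M$, and $[M]^\vir$ lifts $\delta_P(v)$ by the virtual Riemann--Roch theorem \cite{FG,Kha}. The following is a version for tautological classes of the comparison in \cite{KM}.

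\begin{lemma}\label{lem:lift}
An element of $\KK_v$ has at most one lift. If $a$ and $b$ lift $\varphi$ and $\psi$, then $[a,b]$ lifts $\varphi*\psi-\psi*\varphi$.
\end{lemma}

\begin{proof}
Choose $u_0$ with $d=\chi(u_0,v)\neq0$. The algebra $\TT_v^0$ is generated by the homogeneous components $\bar\tau_i(u)$ of $\ch(\mU_u)e^{-\tau_1(u_0)/d}$. Using Adams operations, form the weight zero class $\psi^{kd}(\mU_u)\otimes\det(\mU_{u_0})^{-k}$. Its Chern character is $\sum_i(kd)^i\bar\tau_i(u)$. Varying $k$ and taking products shows that Chern characters of weight zero classes span $\TT^0_v$ up to any given degree. Since $\td(T^\vir)$ is invertible, a lift is unique.

For the second claim, put $y=e^z$ and
\[
f(y)=\int_{a\times b}\ch\big(V(y\mE_1\oplus\mE_2)\big)\,\td(T_1^\vir)\td(T_2^\vir)\,\frac{\td(N(z))}{\mathsf e(N(z))}.
\]
A Chern root $\xi$ of $N_\pm$ contributes $(1-y^{\mp1}e^{-\xi})^{-1}$ to the last factor. Since $a\times b$ has finite degree, $f$ is a rational function with poles only at $0,1,\infty$. At $y=\infty$, the last factor expands into the Chern character of the symmetric algebras and the signed determinant in \eqref{eq:product}. The power of $y$ records the weight for $\mE_1$. By \eqref{eq:kunneth}, the part of weight zero is a sum of external products of tautological classes. So the constant term of $f$ at $\infty$ is $(\varphi*\psi)(V)$. In the same way, its constant term at $0$ is $(\psi*\varphi)(V)$. The difference is $\Res_{y=1}f\,dy/y$. By \eqref{eq:bracket}, this equals $\int_{[a,b]}\ch(V)\td(T^\vir)$.
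\end{proof}

\section{Wall-crossing in the scattering diagram}

\subsection{Consistency}
Let $X$ again be any Fano threefold of Picard rank one, and let $\mathfrak l$ be a $\Lambda$-graded Lie algebra over $\QQ$. Only brackets within the cones $\Lambda_P$ will be used. The product $\prod_{v\in\Lambda_P}\mathfrak l_v$ is pro-nilpotent; call its group $G_P$. For a real linear form $\theta$ on $\Lambda$, each $g\in G_P$ factors uniquely as $g_+g_0g_-$, where the logarithms of the factors are supported on $\theta>0$, $\theta=0$ and $\theta<0$. I call $g_0$ the \emph{middle factor}. By the Baker--Campbell--Hausdorff formula, the $v$-component of $\log g_0$ is a Lie polynomial in the $w$-components of $\log g$ with $w\le v$.

\begin{definition}\label{def:diagram}
A \emph{scattering diagram} with values in $\mathfrak l$ is a family of elements $z_P(v)\in\mathfrak l_v$ for $P\in\mathsf U$, zero unless $v\in\Lambda_P$, with the following property. Put $g_P=\exp\sum_wz_P(w)$, and fix $v\in\Lambda_P$. For all $P'$ sufficiently close to $P$ with $\theta_{P'}(v)=0$, the element $z_{P'}(v)$ is the $v$-component of the logarithm of the middle factor of $g_P$ for $\theta_{P'}$.
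\end{definition}

\begin{proposition}\label{prop:consistent}
The invariants $\varepsilon_P(v)$ form a scattering diagram with values in $\KK$, equipped with the commutator.
\end{proposition}

\begin{proof}
Fix $P$ and $v\in\Lambda_P$, and work modulo the ideal spanned by the classes $w\not\le v$. Choose a rational $R$ that interlaces $P$ and all nearby $P'$. Take $P'$ so close that Lemma \ref{lem:local} holds for $\sigma_{P,R}$, $\sigma'=\sigma_{P',R}$ and all $w\le v$.

For $w\le v$, the lemma shows that $\Mf_P(w)$ is the union of the entire $\sigma'$-HN strata of types $(w_1,\dots,w_n)$ with $\sum w_i=w$ and $w_i\in\Lambda_P$. It also shows that the stack of $\sigma'$-semistable objects of class $w_i$ is open in $\Mf_P(w_i)$, hence quasi-smooth. Theorem \ref{thm:KM} therefore applies. Collect its factors according to the sign of $\theta_{P'}$. This gives
\[
g_P=1+\sum_{w\le v}\delta_P(w)=g_+*g_0*g_-,\qquad g_0=1+\sum_{w\le v,\ \theta_{P'}(w)=0}\delta_{P'}(w).
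\]
It remains to compare $\log g_0$ with \eqref{eq:log} at $P'$. As $P'$ ranges over a compact neighbourhood of $P$, only finitely many decompositions of $v$ in $\Lambda_{P'}$ occur. The condition $w\in\Lambda_{P'}$ is closed in $P'$. After shrinking the neighbourhood, each of them is therefore a decomposition in $\Lambda_P$. So the $v$-component of $\log g_0$ is $\varepsilon_{P'}(v)$.
\end{proof}

\subsection{Reducing the invariants to the initial rays}\label{sec:recursion}
Fix $\kappa$, and identify a point $p=(x,s)$ of the half-plane \eqref{eq:slice} with its cubic. One has $\partial\theta_P/\partial t_j=-m_j$, and so $\partial\theta_P/\partial x=-m$. If $v\in\Lambda_p$, the curve $\theta_P(v)=0$ is therefore an analytic graph $x=x_v(s)$ near $p$. The following estimates control the recursion.

\begin{lemma}\label{lem:flow}
Put $C=6/\min(\kappa,1-\kappa)$. Along any arc of the graph of $x_v$ on which $v\in\Lambda_p$, the root $t_1$ does not increase with $s$, and $t_3$ does not decrease. One has $|dt_j/ds|\le1$, and $s^Cm(v)$ does not decrease.
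\end{lemma}

\begin{proof}
Implicit differentiation gives
\[
\frac{dx_v}{ds}=\frac{\kappa m_1(v)-(1-\kappa)m_3(v)}{m(v)}\in[\kappa-1,\kappa].
\]
This proves the claims about the roots. The form $m_j$ does not depend on $t_j$, and $\partial m_j/\partial t_i=-(m_i-m_j)/(t_i-t_j)$ for $i\neq j$. On $v$, one has $|m_i-m_j|\le m$. Also $|t_i-t_j|\ge s\min(\kappa,1-\kappa)$. Summing the six terms gives $|dm/ds|\le Cm/s$.
\end{proof}

Next I derive the rule at a collision. Let $z$ be a scattering diagram, let $v\in\Lambda_p$, and work modulo the classes $w\not\le v$. Group the finitely many $w\le v$ by the germs $\gamma=x_w$ at $s$. For $s'\neq s$ close to $s$, distinct germs have distinct values, and their order depends only on the sign $\pm$ of $s'-s$. For each sign, $g_p$ factors uniquely as $\prod_\gamma g_\gamma^\pm$ in order of decreasing $\gamma(s')$, where $\log g^\pm_\gamma$ is supported on the classes with germ $\gamma$.

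At the point $p'=(\gamma(s'),s')$, the number $\theta_{p'}(w)$ has the sign of $x_w(s')-\gamma(s')$. So $g_\gamma^\pm$ is the middle factor of $g_p$ for $\theta_{p'}$. By Definition \ref{def:diagram}, the element $z(w)$ takes a constant value $z_p^-(w)$ on its curve just before $p$, and a constant value $z_p^+(w)$ just after $p$. These satisfy
\begin{equation}\label{eq:collision}
\prod_\gamma\exp\Big(\sum_{x_w=\gamma}z_p^-(w)\Big)=\exp\Big(\sum_wz_p(w)\Big)=\prod_\gamma\exp\Big(\sum_{x_w=\gamma}z_p^+(w)\Big).
\end{equation}
The first product is ordered by decreasing $x$ just before time $s$, and the last one by decreasing $x$ just after it. Each of the three families $z_p^-,z_p,z_p^+$ thus determines the other two by Lie polynomials. If all $w\le v$ have the same germ, then $z_p^-(v)=z_p(v)=z_p^+(v)$.

\begin{proposition}\label{prop:recursion}
Let $p_0\in\mathsf H_\kappa$ have time $s>\frac12$, and let $v_0\in\Lambda_{p_0}$. There is a finite Lie polynomial that expresses $z_{p_0}(v_0)$ through the elements $z_p(w)$ at time $\frac12$, for every scattering diagram $z$. It depends only on $\Lambda$, $p_0$ and $v_0$.
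\end{proposition}

\begin{proof}
Let $K\subset\mathsf H_\kappa$ be the compact set of points with $s\ge\frac12$ whose interval $[t_1,t_3]$ is contained in that of $p_0$. Call a pair $(p,v)$ \emph{admissible} if $p\in K$, $v\in\Lambda_p$, and $s^Cm(v)$ is at most its value for $(p_0,v_0)$. Only finitely many classes occur in admissible pairs. If $(p,v)$ is admissible and $w\le v$, then $(p,w)$ is admissible.

Call $p$ a \emph{vertex} if there are admissible pairs $(p,v)$ and $(p,w)$ with distinct germs $x_v$ and $x_w$. Such a point is isolated in the real algebraic set $\{\theta_P(v)=\theta_P(w)=0\}\subset\mathsf H_\kappa$. There are finitely many of these sets, so there are finitely many vertices.

By \eqref{eq:collision}, it suffices to express $z_p^-(v)$ for admissible pairs $(p,v)$ with $s>\frac12$. I use induction on the number of vertices earlier than $p$.

If the curve of $v$ has points $p'$ arbitrarily close before $p$ with $v\notin\Lambda_{p'}$, then $z_p^-(v)=0$. Otherwise, follow the curve backwards from $p$ along the longest open arc that has time $>\frac12$, contains no vertex, and has $v\in\Lambda_{p'}$ at all its points $p'$. By Lemma \ref{lem:flow}, all pairs $(p',v)$ on the arc are admissible. Since no $p'$ is a vertex, all $w\le v$ have the same germ at $p'$. So $z(v)$ is constant on the arc.

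The arc has bounded slope, so it has a lower endpoint $p_1$. The pair $(p_1,v)$ is admissible, because admissibility is a closed condition. Thus $z_p^-(v)=z_{p_1}^+(v)$. There are three cases.
\begin{enumerate}
\item If $p_1$ has time $\frac12$, then \eqref{eq:collision} expresses $z_{p_1}^+(v)$ through the $z_{p_1}(w)$.
\item If $p_1$ is a vertex at a later time, then \eqref{eq:collision} expresses $z_{p_1}^+(v)$ through the $z^-_{p_1}(w)$ with $w\le v$. The induction hypothesis applies to these.
\item Otherwise, $z_{p_1}^+(v)=z_{p_1}^-(v)$. By maximality of the arc, $v$ leaves the cone at points arbitrarily close before $p_1$. So this element is zero.
\end{enumerate}
None of these steps depends on the diagram $z$.
\end{proof}

The proof is the recursion announced in Theorem \ref{thm:first}. When $p_0$ has algebraic coordinates, it is a finite exact computation with plane curves of degree at most three.

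\subsection{Application to sheaves and stable pairs}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Every $P\in\mathsf U$ lies in some $\mathsf H_\kappa$. Combine Propositions \ref{prop:consistent} and \ref{prop:recursion} with the first claim of Proposition \ref{prop:initial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagram}]
Uniqueness follows from Proposition \ref{prop:recursion}. By Proposition \ref{prop:initial} and Example \ref{ex:exceptional}, the only nonzero $\varepsilon_P(v)$ with $s\le\frac12$ are those of the exceptional objects in the statement. They are lifted by the elements $e^v$. By Theorem \ref{thm:fano} and Lemma \ref{lem:lift}, every $\varepsilon_P(v)$ then has a unique lift $z_P(v)\in\g_v$, given by the same Lie polynomial.

The condition in Definition \ref{def:diagram} is a collection of identities between Lie polynomials. They hold for $\varepsilon$, so they hold for $z$ by Lemma \ref{lem:lift}. If all objects of class $v$ are stable, then the virtual class also lifts $\varepsilon_P(v)=\delta_P(v)$. It therefore equals $z_P(v)$.
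\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Up to a shift, the objects parametrized by $M$ are exactly those of some $\Mf_P(v)$. This is Proposition \ref{prop:classical} in cases (I) and (II), and it follows by a shear in case (III). None of these objects is decomposable, so all are stable in $\mC_P$. Both moduli problems are open in the stack of complexes; for stable pairs this uses \cite{PT} and $H^1(\mO_X)=0$. Hence $M$ is the classical truncation of the rigidification of $\Mf_P(v)$. The tangent complex is $(\tau^{\ge1}\RHom(\mE,\mE))[1]$. In nonzero rank, this is the usual trace-free obstruction theory, since $H^{>0}(\mO_X)=0$. Now apply Theorem \ref{thm:diagram} and the invariance of the bracket under shifts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vir}]
In the notation of \S\ref{sec:joyce}, the Virasoro operators of \cite{BLM} are
\[
\mathsf L_k=\mathsf R_k+\sum_{i+j=k}i!\,j!\sum_{u,u'}c_{uu'}\tau_i(u)\tau_j(u'),\qquad k\ge-1,
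\]
where $\mathsf R_k$ is the derivation with $\mathsf R_k\tau_i(u)=i(i+1)\cdots(i+k)\tau_{i+k}(u)$. An element $a\in\g_v$ satisfies the constraints if it vanishes on the image of
\[
\sum_{k\ge-1}\frac{(-1)^k}{(k+1)!}\mathsf L_k\mathsf R_{-1}^{k+1}.
\]
These elements are the physical states of Joyce's vertex algebra, and they are closed under brackets \cite[\S\S3--4]{BLM}; see also \cite[\S4]{Boj}. For $e^v$, the constraints reduce to $\chi(v,v)=1$. The corollary thus follows from Theorem \ref{thm:first}. For stable pairs, these constraints are equivalent to those of \cite{Pan,MOOP} by \cite[\S2]{BLM}.
\end{proof}

\begin{example}
Let $X=\PP^3$ and $P=(t+1)(t+2)(t+3)$, so that $\kappa=\frac12$ and $s=2$. Three initial rays reach this point, carrying
\[
a=e^{[\mO(-1)]},\qquad b=e^{-[\mO(-2)]},\qquad c=e^{[\mO(-3)]}.
\]
The only earlier crossings are those of $\mO(k+1)$ with $\mO(k)[2]$ at time $1$. They create nothing, because the sum of the two classes has virtual dimension $-5$. Hence $g_P=\exp(a)\exp(b)\exp(c)$.

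Among the outgoing elements are $[a,b]$ and $\frac12[a,[a,b]]$. They are the fundamental classes of the space of planes and of the Grassmannian of lines. The ideal sheaf of a point has class $3[\mO(-1)]-3[\mO(-2)]+[\mO(-3)]$. In this class, the bracket $\frac1{3!}\ad(a)^3\frac1{3!}\ad(b)^3c$ has degree $\int_{\PP^3}(1-H)^{-4}=20$. This agrees with the degree $\int_{\PP^3}(c_1c_2-c_3)=24-4$ of the virtual class of the Hilbert scheme of one point.
\end{example}

\end{document}
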